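\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{{}_0\mathcal{F}_0^{(\alpha)}}
\newcommand{\lm}{\lambda_{\max}}
\newcommand{\TW}{\mathrm{TW}_\beta}

\begin{document}

\title[Largest eigenvalue limits for Wishart ensembles]{Largest eigenvalue limits for Wishart beta-ensembles with general covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bloemendal and Vir\'ag described the largest eigenvalue of real, complex and quaternion Wishart matrices with several critical spikes through a diffusion which makes sense for every $\beta>0$. We prove that this diffusion governs the spiked Wishart $\beta$-ensemble for every $\beta>0$ and any finite number of spikes. More generally, we determine all limit laws of the largest eigenvalue as the sample size goes to infinity, with no assumption on the dimension or the covariance. They form a continuous family indexed by a compact set, and the Tracy--Widom law appears under a Lindeberg-type condition. As a corollary, the same results hold for Gaussian $\beta$-ensembles with arbitrary source. The proofs rest on an exact expression of the distribution function as a survival probability for a Loewner evolution, which is derived from Jack hypergeometric functions and their translation invariance.
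\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wishart ensembles}

A Wishart matrix has the form $YY^*$, where the $n$ columns of $Y$ are independent centered Gaussian vectors in dimension $N$. Let $\ell_1\geq\dots\geq\ell_N>0$ be the eigenvalues of their covariance matrix, and let $\beta=1,2,4$ for real, complex and quaternion entries. With $\alpha=2/\beta$ and $k=\min(n,N)$, the nonzero eigenvalues have the density
\begin{equation}\label{wishart}
C_{n,N}\prod_{j=1}^N\ell_j^{-n/\alpha}\prod_{i=1}^k\lambda_i^{(|n-N|+1)/\alpha-1}\,|\Delta_k(\lambda)|^\beta\;
\FF\big(\lambda,0^{(N-k)};-\ell^{-1}/\alpha\big)
\end{equation}
on $(0,\infty)^k$. Here $\Delta_k$ is the Vandermonde determinant and $\FF$ is the hypergeometric function recalled in Section \ref{sec:jack}. Formula \eqref{wishart} defines a probability density for every $\beta>0$, called the Wishart $\beta$-ensemble with general covariance; see \cite{dekv,for13} for recursive matrix models. We write $\lm$ for its largest point.

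The additive counterpart is the Gaussian $\beta$-ensemble with source $a_1\geq\dots\geq a_N$, that is, Dyson's Brownian motion started from $a$. Its density on $\mathbb R^N$ is proportional to
\begin{equation}\label{gauss}
\prod_{i=1}^N e^{-\beta\lambda_i^2/4}\,|\Delta_N(\lambda)|^\beta\;\FF(\lambda;a/\alpha).
\end{equation}

\subsection{Edge parameters}\label{sec:edge}

Throughout, $\beta>0$ is fixed and $m:=n-\alpha$ is assumed positive. Let $c$ be the unique solution in $(0,1/\ell_1)$ of
\[
\sum_{j=1}^N\Big(\frac{c\ell_j}{1-c\ell_j}\Big)^2=m,
\]
and put
\begin{equation}\label{edge}
\mu=\frac mc+\sum_{j}\frac{\ell_j}{1-c\ell_j},\qquad
\sigma^3=\frac m{c^3}+\sum_{j}\Big(\frac{\ell_j}{1-c\ell_j}\Big)^3,\qquad
\omega_j=\frac{\ell_j}{\sigma(1-c\ell_j)} .
\end{equation}
Up to the use of $m$ for $n$, the numbers $\mu$ and $\sigma$ are El Karoui's centering and scaling constants \cite{ek}. With $\omega_j=0$ for $j>N$, the sequence $\omega$ belongs to
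\[
\Omega=\Big\{\omega_1\geq\omega_2\geq\dots\geq0:\ \sum_j\omega_j^3\leq1\Big\},
\]
which is compact and metrizable under coordinatewise convergence.

\subsection{Spiked distributions}

For $\xi\in\mathbb R$ and $w_1\leq\dots\leq w_r$ consider the diffusion
\begin{equation}\label{bv}
dq_i=\frac2{\sqrt\beta}\,dB_i+\Big(\xi+rt-q_i^2+\sum_{j\neq i}\frac2{q_i-q_j}\Big)dt,\qquad q_i(0)=w_i,
\end{equation}
introduced in \cite{bv2}, and set
\[
F_\beta(\xi;w)=\PP(q\text{ does not explode}).
\]
For $r=1$ this is the Riccati diffusion of Ram\'irez, Rider and Vir\'ag. We will use the known fact that in this case
\begin{equation}\label{tw}
\lim_{w\to+\infty}F_\beta(\xi;w)=\TW(\xi),
\end{equation}
where $\TW$ is the Tracy--Widom distribution function, which is continuous; see \cite{rrv} and \cite[Theorem 1.7]{bv1}.

\subsection{Goal and organization of the paper}

The phase transition caused by finitely many spikes was discovered for $\beta=2$ by Baik, Ben Arous and P\'ech\'e \cite{bbp}. One spike was treated by Mo \cite{mo} for $\beta=1$ and by Bloemendal and Vir\'ag \cite{bv1} for all $\beta>0$. For $r$ spikes and $\beta=1,2,4$, the latter authors proved convergence to $F_\beta(\xi;w)$ \cite{bv2}. Their proof uses band matrices over the three division algebras. It leaves open whether $F_\beta(\xi;w)$ is the limit law of the spiked $\beta$-ensembles for other $\beta$ when $r\geq2$. For general $\beta$, Desrosiers and Liu \cite{dl2} found the transition at the level of averaged characteristic polynomials. See also \cite{lst} for recent work on spiked corners processes.

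For covariances far from the identity, Tracy--Widom limits were proved under regularity assumptions in \cite{ek} for $\beta=2$ and in \cite{ls} for $\beta=1$. Limits with infinitely many parameters appear for $\beta=2$ in \cite{bp}. For Dyson's Brownian motion with regular initial data and $\beta\geq1$, see \cite{ah,ly}. We know of no earlier edge limit theorem for \eqref{wishart} with general covariance outside $\beta=1,2,4$.

We prove the following for every $\beta>0$.
\begin{enumerate}
\item With any finite number of critical spikes, the limit law is $F_\beta(\xi;w)$ (Theorem \ref{thm:spike}). This settles the question above.
\item If $n\to\infty$ and $\omega_1\to0$, the limit law is $\TW$ (Theorem \ref{thm:tw}).
\item As $n\to\infty$, the law of $(\lm-\mu)/\sigma$ is approximated, uniformly in $N$ and $\ell$, by a law depending continuously on $\omega\in\Omega$ (Theorem \ref{thm:all}).
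\item The same statements hold for the ensemble \eqref{gauss} (Section \ref{sec:gauss}).
\end{enumerate}

Our starting point is the method of Liu \cite{liu} and Desrosiers and Liu \cite{dl}. They write an ensemble average as a Jack hypergeometric function and use translation invariance to place the origin at a saddle point. We apply this to $\PP(\lm\leq x)$. Since the number of variables now grows, we replace steepest descent by the differential system of the hypergeometric function, which is due to Muirhead \cite{mu} for $\beta=1$ and was used numerically for the largest eigenvalue in \cite{hntt}. Once the translation parameter is kept as a variable, each equation becomes the generator of a Loewner evolution. This way of reading such equations, and the relation $\kappa=8/\beta$, are familiar from the theory of SLE \cite{cardy,dub}.

Section \ref{sec:jack} derives the differential equations. Section \ref{sec:diff} gives the exact representation and uniform tail bounds. Sections \ref{sec:spike} and \ref{sec:all} treat finitely many spikes and general covariance, respectively. Section \ref{sec:gauss} passes to the Gaussian ensemble.

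\section{Jack polynomials and hypergeometric functions}\label{sec:jack}

\subsection{Hypergeometric series}

Let $P_\kappa$ be the monic Jack polynomial with parameter $\alpha$ in $N$ variables. Write $[a]_\kappa=\prod_i(a-(i-1)/\alpha)_{\kappa_i}$ and $h_\kappa=\prod_{(i,j)\in\kappa}(1+\kappa_i-j+(\kappa_j'-i)/\alpha)$. The entire functions we need are
\[
\FF(x;y)=\sum_\kappa\frac{P_\kappa(x)P_\kappa(y)}{h_\kappa P_\kappa(1^{(N)})},\qquad
{}_1F_1^{(\alpha)}(a;b;y)=\sum_\kappa\frac{[a]_\kappa}{[b]_\kappa}\frac{P_\kappa(y)}{h_\kappa}.
\]
The following facts are standard \cite[Chapters 12 and 13]{for}, \cite{kaneko,ks,yan}. The $P_\kappa$ have nonnegative coefficients, and
\begin{equation}\label{binom}
\frac{P_\kappa(1^{(k)})}{P_\kappa(1^{(N)})}=\frac{[k/\alpha]_\kappa}{[N/\alpha]_\kappa},\qquad
\sum_\kappa\frac{[a]_\kappa}{h_\kappa}P_\kappa(y)=\prod_j(1-y_j)^{-a}\quad(|y_j|<1).
\end{equation}
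The mean of $P_\kappa(t)/P_\kappa(1^{(k)})$ under the normalized weights $|\Delta_k(t)|^\beta\prod t_i^{a-1}e^{-t_i}$ on $(0,\infty)^k$ and $|\Delta_k(t)|^\beta\prod t_i^{a-1}$ on $(0,1)^k$ is, respectively,
\begin{equation}\label{kadell}
[a+(k-1)/\alpha]_\kappa\qquad\text{and}\qquad\frac{[a+(k-1)/\alpha]_\kappa}{[a+1+2(k-1)/\alpha]_\kappa}.
\end{equation}
Finally, $F={}_1F_1^{(\alpha)}(a;b;y)$ satisfies, for each $i$,
\begin{equation}\label{muirhead}
y_i\partial_i^2F+(b-y_i)\partial_iF+\frac1\alpha\sum_{j\neq i}\frac{y_j}{y_i-y_j}(\partial_i-\partial_j)F=aF .
\end{equation}

\subsection{Translation invariance with application}\label{sec:states}

For scalars $a,b$ one has \cite{dl,liu}
\begin{equation}\label{transl}
\FF(a+x;b+y)=e^{Nab+a\sum y_j+b\sum x_j}\;\FF(x;y).
\end{equation}
This suggests writing $\ell_j^{-1}=g-f_j$ with a free parameter $g$. We call $X=(n,x,g,f)$, with $x\in\mathbb R$ and $g>f_1\geq\dots\geq f_N$, a \emph{state}, and we put $u(X)=\PP(\lm\leq x)$.

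\begin{proposition}\label{prop:pde}
For a suitable $C_{n,N}$ independent of $\ell$, \eqref{wishart} is a probability density, and $\E\sum_i\lambda_i=n\sum_j\ell_j$. For $x>0$,
\begin{equation}\label{const}
u=C'_{n,N}\prod_{j=1}^N y_j^{n/\alpha}\ {}_1F_1^{(\alpha)}\Big(\frac n\alpha;\frac{n+N-1}\alpha+1;-y\Big),\qquad y_j=\frac{x(g-f_j)}\alpha .
\end{equation}
Moreover $\mathcal L_iu=0$ for each $i$, where $\partial_j=\partial/\partial f_j$ and
\begin{equation}\label{Li}
\mathcal L_i=\alpha\partial_i^2+\Big(\frac m{g-f_i}-x\Big)\partial_i+\sum_{j\neq i}\Big(\frac{\partial_i-\partial_j}{f_i-f_j}-\frac{\partial_j}{g-f_i}\Big).
\end{equation}
\end{proposition}

Formula \eqref{const} goes back to \cite{con} for $\beta=1$ and to \cite{dekv} for general $\beta$. We include the derivation because it also covers $n<N$.

\begin{proof}
Choose $g$ so large that all $f_j\geq0$. By \eqref{transl} the last factor of \eqref{wishart} equals $e^{-g\sum\lambda_i/\alpha}\,\FF(\lambda,0^{(N-k)};f/\alpha)$. As in \cite{liu}, this is a series of nonnegative terms. We integrate it termwise by \eqref{kadell}. Since $[k/\alpha]_\kappa[\max(n,N)/\alpha]_\kappa=[n/\alpha]_\kappa[N/\alpha]_\kappa$, \eqref{binom} shows that the integral is a constant times $\prod_j(g-f_j)^{-n/\alpha}$. This gives the normalization, and differentiation in $g$ gives the mean. Termwise integration of \eqref{wishart} over $(0,x)^k$ gives \eqref{const} in the same way.

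Let $a=n/\alpha$ and $b=(n+N-1)/\alpha+1$, and substitute \eqref{const} into \eqref{muirhead}. The coefficient of $u$ is $ay_i^{-1}(a+1-b+(N-1)/\alpha)=0$. What remains is
\[
y_i\partial_{y_i}^2u+(b-2a+y_i)\partial_{y_i}u+\frac1\alpha\sum_{j\neq i}\frac{y_j}{y_i-y_j}(\partial_{y_i}-\partial_{y_j})u=0 .
\]
Divide by $y_i$, use $\frac{y_j}{y_i(y_i-y_j)}=\frac1{y_i-y_j}-\frac1{y_i}$, and change variables to $f$. The result is $\mathcal L_iu=0$. For $x\leq0$ this is trivial since $u=0$.
\end{proof}

To a state we attach the function
\[
Z(v)=-x+\frac m{g-v}+\sum_{j=1}^N\frac1{v-f_j}.
\]
It is strictly convex on $(f_1,g)$, with minimum at $v_*=g-c$. With $s=(x-\mu)/\sigma$, \eqref{edge} reads
\begin{equation}\label{coord}
\sigma^3=\tfrac12Z''(v_*),\qquad s=-\frac{Z(v_*)}\sigma,\qquad\omega_j=\frac1{\sigma(v_*-f_j)} .
\end{equation}
We call $(s,\omega)$ the \emph{coordinates} of the state.

Neither $u$ nor the coordinates change under a common translation of $g$ and $f$, or under $(x,g,f)\mapsto(x/a,ag,af)$ with $a>0$. We may therefore \emph{normalize} a state so that $v_*=0$ and $\sigma=1$. Then $f_j=-1/\omega_j$ and
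\begin{equation}\label{normal}
\begin{gathered}
Z(v)=-s+v^2\Big(\sum_j\frac{\omega_j^3}{1+\omega_jv}+\frac{mg^{-3}}{1-v/g}\Big),\\
\sum_j\omega_j^2=\frac m{g^2},\qquad\sum_j\omega_j^3+\frac m{g^3}=1 .
\end{gathered}
\end{equation}
In particular $g\geq m^{1/3}$.

\begin{remark}\label{rem:cont}
Suppose that along a sequence of states $g\to\infty$, each $f_j$ converges in $[-\infty,\infty)$ with $\lim f_1$ finite, and $Z$ converges locally uniformly in $\mathbb C$ away from these limits. (We set $f_j=-\infty$ for $j>N$.) If the limit function has a critical point to the right of $\lim f_1$, then $v_*$ tends to it by strict convexity. The coordinates then tend to the values that \eqref{coord} assigns to the limit function.
\end{remark}

\section{Diffusion representation}\label{sec:diff}

\subsection{Repelling systems}\label{sec:repel}

The stochastic systems below have additive noise. Their drift consists of a locally Lipschitz part and of repulsions: for certain pairs $(i,j)$, a positive multiple of $1/(f_i-f_j)$ acts on $f_i$ and its opposite acts on $f_j$. A solution must have integrable drift and keep the weak order of each such pair. Collisions are allowed.

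Let $f,\tilde f$ be two solutions with the same noise and let $\delta=f-\tilde f$. For convex $\chi$, a repelling pair contributes to $\frac d{dt}\sum_i\chi(\delta_i)$ a positive multiple of
\begin{equation}\label{monotone}
-\frac{(\chi'(\delta_i)-\chi'(\delta_j))(\delta_i-\delta_j)}{(f_i-f_j)(\tilde f_i-\tilde f_j)}\leq0 .
\end{equation}
Taking $\chi(\delta)=\delta^2$ and using Gronwall's inequality gives pathwise uniqueness. It also gives \emph{stability}: on bounded time intervals and in bounded regions, uniformly small changes of the initial point and of the regular drift cause uniformly small changes of the solution. Taking $\chi(\delta)=\delta_+^2$ shows that solutions of \eqref{bv} are monotone in the initial point.

We use two existence results, valid for all $\beta>0$ and also for coinciding initial points. Dyson's system, that is \eqref{bv} with only the repulsion in the drift, has a global solution \cite[Theorem 3.1]{cl}. So does the system
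\[
dW=\sqrt{2\alpha}\,dB+\sum_{j\geq2}\frac{dt}{W-f_j},\qquad df_j=\frac{dt}{f_j-W},\qquad f_j\leq W,
\]
which after a linear time change drives $\mathrm{SLE}_{8/\beta}(2,\dots,2)$ \cite[Section 2.2]{ms}. The other drifts below are added by Girsanov's theorem up to stopping times before which they are bounded. By pathwise uniqueness, all solutions are strong.

\subsection{An exact formula}

Keep $n$ and $x$ fixed, write $W=f_1$, and let a state evolve by
\begin{equation}\label{loewner}
\begin{gathered}
dW=\sqrt{2\alpha}\,dB+\Big(-x+\frac{m+1}{g-W}+\sum_{j\geq2}\frac1{W-f_j}\Big)dt,\\
df_j=\frac{dt}{f_j-W}\quad(j\geq2),\qquad dg=\frac{dt}{g-W},
\end{gathered}
\end{equation}
until $W$ meets $g$.

\begin{theorem}[Exact representation]\label{thm:exact}
The process $u(X_t)$ is a martingale. For $x>0$,
\[
\PP(\lm\leq x)=\PP(W\text{ never meets }g).
\]
\end{theorem}

\begin{proof}
The generator of \eqref{loewner} is $\mathcal L_1+(g-f_1)^{-1}(\partial_g+\sum_j\partial_j)$. It annihilates $u$, by Proposition \ref{prop:pde} and translation invariance. Since $u$ is smooth and bounded, the first claim follows from It\^o's formula.

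Subtracting $g_t-g_0$ from all positions gives an equivalent system in which $g$ is constant:
\begin{equation}\label{fixed}
dW=\sqrt{2\alpha}\,dB+z_t(W)\,dt,\qquad\dot f_j=-\frac1{W-f_j}-\frac1{g-W},
\end{equation}
where $z_t(v)=Z_t(v)-1/(v-W)$. All terms of $z_t(W)$ other than $-x$ are positive. Since $W<g$, their integrals are finite on bounded time intervals. Hence, if $W$ meets $g$, the $f_j$ have finite limits at that time, and $u(X_t)\to0$ by \eqref{const}.

Since the drift is at least $-x$, from any state with $W\geq-L$ the probability of meeting $g$ is bounded below by a positive constant depending on $L$. By L\'evy's zero-one law, $W\to-\infty$ along integer times if $W$ never meets $g$. In that case $1-u(X_t)\leq nN/(x(g-W))\to0$, by Markov's inequality and Proposition \ref{prop:pde}. Martingale convergence completes the proof.
\end{proof}

\subsection{Tail bounds}\label{sec:tails}

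In this subsection we run \eqref{fixed} from a normalized state with $m\geq64$, so that $g\geq4$. The poles $f_j$, $j\geq2$, move to the left. Therefore, for $0\leq v<g$, $z_t(v)$ is nonincreasing in $t$ and
\begin{equation}\label{slope}
z_t'(v)\geq z_0'(0)=\omega_1^2 .
\end{equation}
The basic identity, which can be checked one pole at a time, is
\begin{equation}\label{identity}
z_t(W)=z_t(v)+\frac{(W-v)(g-v)}{g-W}\,z_t'(v)-(W-v)^2\,\partial_tz_t(v).
\end{equation}

Put $\omega_j(t)=-1/f_j(t)$ and $y=z_0(0)-z_t(0)=\sum_{j\geq2}(\omega_j-\omega_j(t))$. With sums over $j\geq2$,
\begin{align}
z_t(v)&=z_t(0)+z_t'(0)v+v^2\Big(\sum\frac{\omega_j(t)^3}{1+\omega_j(t)v}+\frac{mg^{-3}}{1-v/g}\Big),\label{taylor}\\
\dot y&=\sum\frac{\omega_j(t)^3}{1+\omega_j(t)W}+\frac{mg^{-2}-z_t'(0)}{g-W}.\label{ydot}
\end{align}
Moreover,
\begin{equation}\label{change}
0\leq z_t'(0)-z_0'(0)\leq2\omega_2y,\qquad0\leq\sum(\omega_j^3-\omega_j(t)^3)\leq3\omega_2^2y .
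\end{equation}
We have $z_0(0)=-s-\omega_1$ and $W_0-1\geq-2/\omega_1$. Hence \eqref{identity} at $v=0$ gives
\begin{equation}\label{lower}
z_t(W)\geq-s-3-5y+W^2\dot y\qquad\text{as long as }W\geq W_0-1 .
\end{equation}

\begin{lemma}\label{lem:drift}
Let $K>\alpha$ and $\delta>0$. Suppose that $z_t(W)\geq K+\frac15(1+W^2)\dot y$ up to some stopping time. Then, outside an event of probability at most $e^{-K/\alpha}+e^{-(K/\alpha-1)\delta}$, we have up to that time
\[
W>W_0-1\qquad\text{and}\qquad y/5<\arctan W-\arctan W_0+\delta .
\]
\end{lemma}

\begin{proof}
We have $|\arctan''|\leq\arctan'\leq1$. By It\^o's formula, both $\exp(-KW/\alpha)$ and $\exp\{(K/\alpha-1)(y/5-\arctan W)\}$ are therefore supermartingales up to the stopping time. Apply the maximal inequality.
\end{proof}

\begin{proposition}\label{prop:tails}
There is a constant $C=C(\beta)$ such that every state with $m\geq64$ satisfies
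\[
u\leq Ce^{s/C},\qquad1-u\leq Ce^{-s/C}.
\]
\end{proposition}

\begin{proof}
We may assume that $|s|$ is large and $x>0$.

Let $s<0$, and stop when $y=20$ or $W=W_0-1$. By \eqref{ydot} and \eqref{normal}, $\dot y\leq2$ when $|W|\leq1/2$. Hence $W^2\dot y\geq\frac15(1+W^2)\dot y-1$ for all $W$. By \eqref{lower}, Lemma \ref{lem:drift} applies with $K=|s|-104$ and $\delta=1/2$. Outside its exceptional event neither stopping condition occurs, because $5(\pi+1/2)<20$. The drift then stays above $K$, and $W$ meets $g$. The first bound follows from Theorem \ref{thm:exact}.

Let $s>0$ and put $Y=-z_t(2)$. This process is nondecreasing, and $Y_0\geq s-8$ by \eqref{normal}. By \eqref{slope} and \eqref{identity},
\begin{equation}\label{upper}
z_t(W)\leq-Y+\mathbf 1_{\{W\leq0\}}(2-W)^2\dot Y\qquad(W\leq1).
\end{equation}
For $Y\geq2\alpha$ and $W\leq1$ define
\[
\phi_Y(W)=\int_{-\infty}^W\frac{e^{(Y/\alpha-2)v_+}}{(2-v)^2}\,dv,\qquad
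H(W,Y)=\frac{\phi_Y(W)}{\phi_Y(1)}+\int_Y^\infty\frac{d\eta}{\phi_\eta(1)} .
\]
Then $\alpha\phi_Y''\leq Y\phi_Y'$. The ratio $\phi_Y(W)/\phi_Y(1)$ is nonincreasing in $Y$, since it is the distribution function of a measure tilted by the nondecreasing function $v_+$. By \eqref{upper} the drift of this ratio is at most $\dot Y/\phi_Y(1)$, which the second term of $H$ cancels. Thus $H$ is a supermartingale until $W=1$, where $H\geq1$. Consequently
\[
1-u\leq\PP(W\text{ reaches }1)\leq H(W_0,Y_0).
\]
This is exponentially small in $s$, because $\phi_Y(W_0)\leq1/2$ and $\phi_Y(1)$ grows exponentially.
\end{proof}

\section{Limits for finitely many spikes}\label{sec:spike}

\subsection{General procedure}

For $w_1\leq\dots\leq w_r$, let $s(\xi,w)$ be the value that \eqref{coord} assigns to
\begin{equation}\label{Zspike}
Z(v)=v^2-\xi+\sum_{i=1}^r\frac1{v+w_i}.
\end{equation}
The minimum point $v_*>-w_1$ satisfies $2v_*=\sum(v_*+w_i)^{-2}$. Hence $v_*>0$ and $\sigma\leq1+\sqrt{2v_*}$. Also $Z(v_*)\geq v_*^2-\xi$. We obtain two estimates.
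\begin{enumerate}
\item[(a)] $s(\xi,w)\to-\infty$ as $w_1\to-\infty$ with $\xi$ bounded above.
\item[(b)] If $K\geq3\sqrt r$, $\xi\geq\xi_0(K)$ and $w_1\geq-\sqrt\xi+K\xi^{-1/4}$, then $s(\xi,w)\geq K/6$.
\end{enumerate}
For (b), note that $Z(\sqrt\xi-\frac K2\xi^{-1/4})\leq-\frac K2\xi^{1/4}$. This forces $v_*\leq\sqrt\xi$ and $\sigma\leq3\xi^{1/4}$.

Let $\tau$ be the explosion time of \eqref{bv} and let $\xi_t=\xi+rt$. The sum $\sum q_i$ has drift at most $r\xi_t$. So $\tau$ is the limit, as $L\to\infty$, of the times at which $q_1$ reaches $-L$.

\begin{lemma}\label{lem:long}
On the event $\tau=\infty$ we have $\limsup_{t\to\infty}s(\xi_t,q(t))=\infty$ almost surely.
\end{lemma}

\begin{proof}
Consider \eqref{bv} with large $\xi$. In the variables $\eta_i=\xi^{1/4}(q_i+\sqrt\xi)$ and $t'=\sqrt\xi\,t$ it becomes
\[
d\eta_i=\sqrt{2\alpha}\,dB_i+\Big(2\eta_i+\xi^{-3/4}(rt'-\eta_i^2)+\sum_{j\neq i}\frac2{\eta_i-\eta_j}\Big)dt' .
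\]

Suppose that $\eta_1(0)\leq0$. The repulsion on $\eta_1$ is negative, so $\eta_1$ lies below the linear diffusion with drift $2\eta+rt'$ started at $0$. With a positive probability independent of $\xi$, that diffusion tends to $-\infty$ exponentially fast. On this event $\eta_1$ explodes. Otherwise $\zeta=\eta_1-\sqrt{2\alpha}B_1$ would eventually be negative and satisfy $d\zeta/dt'\leq-\frac12\xi^{-3/4}\zeta^2$, which is impossible for all large times.

Suppose that $\eta_1(0)\geq0$. Then $\eta$ lies above the solution started at the origin. By stability, as $\xi\to\infty$ the latter converges on $[0,1]$ to the solution without the term in $\xi^{-3/4}$. This limit is $e^{2t'}$ times a time-changed Dyson Brownian motion started at the origin. At $t'=1$ it is a dilated Gaussian $\beta$-ensemble. Hence $\PP(\eta_1(1)>K)\geq c_K>0$ for each $K$ and all large $\xi$.

Now use the Markov property at integer times. By the first case and L\'evy's zero-one law, on $\tau=\infty$ we have $q_1(t)>-\sqrt{\xi_t}$ for all large integers $t$. By the second case and the conditional Borel--Cantelli lemma, for every $K$ the condition in (b) then holds at arbitrarily large times.
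\end{proof}

\begin{proposition}\label{prop:spike}
Consider a sequence of states with $n\to\infty$, $g\to\infty$, $f_i\to-w_i$ for $i\leq r$, and $f_{r+1}\to-\infty$. Suppose that
\[
z(v):=Z(v)-\sum_{i\leq r}\frac1{v-f_i}\longrightarrow v^2-\xi
\]
locally uniformly in $\mathbb C$. Then $u\to F_\beta(\xi;w)$.
\end{proposition}

\begin{proof}
Run the process with generator $\mathcal L_1+\dots+\mathcal L_r$, namely
\begin{align*}
df_i&=-\sqrt{2\alpha}\,dB_i+\Big(z_t(f_i)+\sum_{l\leq r,\,l\neq i}\Big(\frac2{f_i-f_l}-\frac1{g-f_l}\Big)\Big)dt&&(i\leq r),\\
\dot f_j&=-\sum_{i\leq r}\Big(\frac1{f_i-f_j}+\frac1{g-f_i}\Big)&&(j>r).
\end{align*}
Stop it at a fixed time $T$, or earlier if one of $f_1,\dots,f_r$ leaves a fixed interval $[-L,L]$. By Proposition \ref{prop:pde}, $u(X_t)$ is a martingale.

First we identify the limit of the process. Formulas \eqref{taylor}--\eqref{change} remain valid with sums over $j>r$, with $\omega_2$ replaced by $-1/f_{r+1}(0)=o(1)$, and with the right side of \eqref{ydot} summed over $W=f_1,\dots,f_r$. By assumption $z_0'(0)\to0$ and $z_0''(0)\to2$. Thus \eqref{ydot} shows that $y$ is bounded, and \eqref{change} gives $z_t'(0)=o(1)$ and $z_t''(0)=2+o(1)$. It follows that
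\[
\dot y=r+o(1),\qquad z_t(v)=v^2-\xi_t+o(1),
\]
uniformly in the path and locally uniformly in $v$. By stability, $-f_i\to q_i$ uniformly as long as $t\leq T$ and $\max|q_i|\leq L-1$.

Secondly we choose a stopping time for $q$. Fix $\varepsilon,S>0$, and take $T_0$ with $\PP(T_0<\tau<\infty)<\varepsilon$. Let $A$ be the event that $q_1$ reaches $-L_0$ by time $T_0$. For large $L_0$, the events $A$ and $\{\tau<\infty\}$ differ by probability less than $2\varepsilon$, and by (a) we have $s(\xi_t,q(t))\leq-S$ at the hitting time. Let $\vartheta$ be this hitting time on $A$. Off $A$, let it be the first time after $T_0$ at which $s(\xi_t,q(t))\geq S$. By Lemma \ref{lem:long} we can choose $T$ and $L$ so that, outside probability $2\varepsilon$, we have $\vartheta\leq T$ and $\max|q_i|<L-1$ up to time $\vartheta$. We stop earlier if one of these bounds is reached.

Finally, $u(X_0)=\E\,u(X_\vartheta)$. By Remark \ref{rem:cont}, the $s$-coordinate of $X_\vartheta$ tends to $s(\xi_\vartheta,q(\vartheta))$. Proposition \ref{prop:tails} and Fatou's lemma give
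\[
\limsup|u(X_0)-\PP(\tau=\infty)|\leq4\varepsilon+Ce^{-S/C}.
\]
Since $\varepsilon$ and $S$ are arbitrary, the proof is complete.
\end{proof}

\subsection{Spiked limits}

\begin{theorem}[Spiked limit]\label{thm:spike}
Fix $\beta>0$ and $r\geq1$. Compute $c,\mu,\sigma$ from $\ell_{r+1},\dots,\ell_N$ alone. Suppose that $n\to\infty$ and
\[
\sigma(\ell_i^{-1}-c)\to w_i\in\mathbb R\quad(i\leq r),\qquad\sigma(\ell_{r+1}^{-1}-c)\to\infty .
\]
Then $\PP(\lm\leq\mu+\sigma\xi)\to F_\beta(\xi;w_1,\dots,w_r)$ for every $\xi$.
\end{theorem}

In the classical spiked model $\ell_{r+1}=\dots=\ell_N=1$. With $N'=N-r$ we then have
\[
c^{-1}=1+\sqrt{N'/m},\qquad\mu=(\sqrt m+\sqrt{N'})^2,\qquad\sigma=\sqrt\mu\,(m^{-1/2}+N'^{-1/2})^{1/3}.
\]
Here $\sigma(1-c)\geq N'^{1/3}$, so the last hypothesis holds whenever $N\to\infty$.

\begin{proof}
Take the state $x=\mu/\sigma+\xi$, $g=\sigma c$, $f_j=-\sigma(\ell_j^{-1}-c)$. Without its first $r$ poles it is normalized, with $s=\xi$. By \eqref{normal} the hypotheses of Proposition \ref{prop:spike} hold.
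\end{proof}

The sum over $i$ of the following equations is the partial differential equation of \cite{bv2}.

\begin{coro}[Differential system]
The function $F=F_\beta(\xi;w)$ is continuous. It tends to $0$ as $w_1\to-\infty$ with $\xi$ bounded above, and to $1$ as $\xi\to\infty$ with $w_1$ bounded below. Where the $w_i$ are distinct it is smooth, and for each $i=1,\dots,r$,
\begin{equation}\label{system}
\partial_\xi F+\frac2\beta\partial_{w_i}^2F+(\xi-w_i^2)\partial_{w_i}F+\sum_{j\neq i}\frac{\partial_{w_i}F-\partial_{w_j}F}{w_i-w_j}=0 .
\end{equation}
\end{coro}

\begin{proof}
Let $N=n+r$, and define $g,h>0$ by $m/g^2=n/h^2$ and $m/g^3+n/h^3=1$. Then $m/g+n/h=gh$. Take $x=gh+\xi$, $f_i=-w_i$ for $i\leq r$, and $f_j=-h$ for $j>r$. By Proposition \ref{prop:spike}, $u\to F$ along every convergent sequence of arguments $(\xi,w)$. So the convergence is locally uniform and $F$ is continuous. The boundary values follow from (a), (b) and Proposition \ref{prop:tails}.

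By \eqref{const}, $x\partial_xu+\sum_j(g-f_j)\partial_ju=0$. The terms of $\mathcal L_iu$ containing $\partial_ju$ with $j>r$ therefore add up to
\[
\frac{x\partial_xu+\sum_{j\leq r}(g-f_j)\partial_ju}{(f_i+h)(g-f_i)} .
\]
Thus $\mathcal L_iu=0$ is a closed equation in $(\xi,w)$. Its coefficients converge, with their derivatives, to those of \eqref{system}. Hence \eqref{system} holds in the sense of distributions. The sum of the equations is parabolic with smooth coefficients, so $F$ is smooth.
\end{proof}

\subsection{Tracy--Widom limits}

\begin{theorem}[Tracy--Widom limit]\label{thm:tw}
Fix $\beta>0$. If $n\to\infty$ and $\omega_1\to0$, then $\PP(\lm\leq\mu+\sigma s)\to\TW(s)$ uniformly in $s$.
\end{theorem}

\begin{proof}
Since $\TW$ is continuous, it suffices to treat a fixed $s$. Fix a large $L$, and run \eqref{fixed} from the normalized state, where $W_0=-1/\omega_1\to-\infty$. Stop when $W=-L$, $W=W_0-1$ or $y=1$. Until then, \eqref{normal}, \eqref{ydot} and \eqref{change} give
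\[
\dot y\geq(1-o(1))\frac g{g+|W|},\qquad\text{so that eventually}\qquad W^2\dot y\geq L^2/2 .
\]
By \eqref{lower}, Lemma \ref{lem:drift} applies with $K=L^2/4-s-8$ and $\delta=1/L$. Hence, outside probability $\varepsilon_L$, the process reaches $W=-L$ with $0\leq y\leq10/L$. Here $\varepsilon_L\to0$ as $L\to\infty$.

At that time $z_t(v)=v^2-s-y+o(1)$, uniformly in the path, by \eqref{taylor} and \eqref{change}. Now $u(X_t)$ is a martingale and $u$ is monotone in $x$. Proposition \ref{prop:spike} with $r=1$ therefore gives
\[
F_\beta(s;L)-\varepsilon_L\leq\liminf u\leq\limsup u\leq F_\beta(s+10/L;L)+\varepsilon_L .
\]
Let $L\to\infty$ and use \eqref{tw}.
\end{proof}

\section{Limits for general covariance}\label{sec:all}

We now remove all assumptions on the covariance. The main step is a coupling of states with nearby coordinates. Fix a metric on the compact space $\overline\Omega=[-\infty,\infty]\times\Omega$.

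\begin{proposition}\label{prop:couple}
Let $X,\tilde X$ be two sequences of normalized states with $n,\tilde n\to\infty$. Suppose that their coordinates have the same limit $(s^*,\omega^*)$, with $s^*$ finite and $\omega_1^*>0$. Let $L>2+1/\omega_1^*$. Run \eqref{loewner} from all these states with one Brownian motion. Let $\vartheta$ be the minimum of $1$ and the first time at which $W$ or $\tilde W$ leaves $(-L,L)$.
\begin{enumerate}
\item[(i)] Almost surely, the distance between the coordinates of $X_\vartheta$ and $\tilde X_\vartheta$ tends to $0$.
\item[(ii)] Given $S$, if $L$ is large enough there is an event $A$ of positive probability on which both $s$-coordinates are eventually below $-S$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Take any $R\geq L+4$ such that $1/R$ is none of the $\omega_j^*$. Let $r\geq1$ be the number of $j$ with $\omega_j^*>1/R$, and put
\[
\hat z_t(v)=Z_t(v)-\sum_{j\leq r}\frac1{v-f_j(t)},\qquad
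\nu=\sum_{j>r}\omega_j^3\delta_{\omega_j}+\frac m{g^3}\delta_{-1/g}.
\]
The measures $\nu$ and $\tilde\nu$, formed at time $0$, are eventually supported in $[-1/R,1/R]$. By \eqref{normal} they have the same weak limit, namely $\sum_{j>r}(\omega_j^*)^3\delta_{\omega_j^*}+(1-\sum_j(\omega_j^*)^3)\delta_0$.

For complex $|\zeta|\geq R-1$ and $t\leq\vartheta$, solve $\dot h_t=1/(h_t-W)$ with $h_0=\zeta$. The solution is analytic in $\zeta$, stays within distance $1$ of $\zeta$, and equals $\zeta+O(1/\zeta)$ at infinity. Hence, for $|v|\leq R-3$, the function
\[
\psi_t(v,\zeta)=\zeta^3\Big(\frac1{v-h_t(\zeta)}-\frac1{v-\zeta}\Big)
\]
is analytic in $|\zeta|\geq R-1$, including $\zeta=\infty$. On the circle $|\zeta|=R-1$ it is bounded, and it is Lipschitz in $v$ and in the path $W$ for the uniform norm, with constants depending only on $R$. By the maximum principle the same holds outside the circle. By Cauchy's estimate, the functions $\eta\mapsto\psi_t(v,-1/\eta)$ are equicontinuous on $[-1/R,1/R]$.

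In \eqref{loewner} the poles $f_j$, $j>r$, and the pole $g$ all move by the flow $h_t$. Therefore
\[
\hat z_t(v)=-s+\sum_{j\leq r}(\omega_j^2v-\omega_j)+\int\Big(\frac{v^2}{1+\eta v}-\psi_t(v,-1/\eta)\Big)\nu(d\eta).
\]
It follows that $\hat z_t$ is bounded on $|v|\leq R-3$. The values of this function for the two systems, at points $v$ and $\tilde v$, differ by at most
\[
o(1)+C_R|v-\tilde v|+C_R\sup_{[0,t]}|W-\tilde W| .
\]
The drift of $(W,f_2,\dots,f_r)$ consists of repulsions and of the term $\hat z_t(W)+o(1)$ acting on $W$. By \eqref{monotone} and Gronwall's inequality, $f_j-\tilde f_j\to0$ for $j\leq r$, uniformly on $[0,\vartheta]$. The two functions $\hat z_t$ then also differ by $o(1)$.

Fix a Brownian path. Since $R$ is arbitrary, by Montel's theorem every subsequence has a further subsequence along which $Z_\vartheta$ and $\tilde Z_\vartheta$, and their poles, have the same limits. Write the limit function as
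\[
z_\infty(v)+\frac1{v-W_\infty}.
\]
The systems \eqref{loewner} and \eqref{fixed} differ by a translation of size $o(1)$. So \eqref{slope} gives $z_\infty'\geq(\omega_1^*)^2$ on $[1,\infty)$. The limit function thus has a critical point to the right of $W_\infty$, and Remark \ref{rem:cont} proves (i).

(ii) By the above, the drifts of $W$ and $\tilde W$ are bounded below by some $-C_L$, with $C_L\geq1$. Let $A$ be the event that $\sqrt{2\alpha}B$ reaches $2L+1$ before it reaches $-1/2$ and before time $1/(2C_L)$. Then $\PP(A)>0$. On $A$ we have $W\geq W_0-1>-L$ up to time $\vartheta$, the same holds for $\tilde W$, and $W_\infty=L$.

For $j\geq2$ put $d_j=W_0-1-f_j$, so that $d_j(0)\geq-1$. On $A$ we have $\dot d_j\leq1/d_j$ whenever $d_j>0$. Hence $d_j(\vartheta)\leq(d_j(0)_+^2+2)^{1/2}$. Thus $f_j$ moves by at most $C_0\omega_j$, with $C_0$ depending only on $\omega_1^*$. Also $g$ eventually moves by at most $2/g$. By \eqref{normal} it follows that
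\[
|z_\infty(1)|+|z_\infty'(1)|\leq C_1,\qquad0\leq z_\infty''\leq2\ \text{ on }[1,\infty),
\]
with $C_1$ independent of $L$.

At the critical point $v_*>L$ we have $(v_*-L)^{-2}=z_\infty'(v_*)\leq C_1+2v_*$. Hence $\sigma\leq1+\sqrt{C_1+2v_*}$, while the critical value is at least $(\omega_1^*)^2(v_*-1)-C_1$. By \eqref{coord} the limiting $s$-coordinate is below $-S$ when $L$ is large.
\end{proof}

\begin{theorem}[Uniform limit]\label{thm:all}
For every $\beta>0$ there are distribution functions $G_{\beta,\omega}(s)$, $\omega\in\Omega$, jointly continuous in $(s,\omega)$, such that
\[
\lim_{n\to\infty}\ \sup_{N,\,\ell,\,s}\ \big|\PP(\lm\leq\mu+\sigma s)-G_{\beta,\omega}(s)\big|=0,
\]
where $\mu,\sigma,\omega$ are given by \eqref{edge}. Moreover $G_{\beta,0}=\TW$, and $G_{\beta,\omega}(s)=F_\beta(\xi;w)$ when $(s,\omega)$ are the coordinates of \eqref{Zspike}.
\end{theorem}

\begin{proof}
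Consider the supremum of $|u(X)-u(\tilde X)|$ over pairs of states with $n,\tilde n\geq1/\delta$ whose coordinates are within distance $\delta$. Let $D$ be its limit as $\delta\to0$. We claim that $D=0$.

By compactness there are two sequences of normalized states with $n,\tilde n\to\infty$ and $|u(X)-u(\tilde X)|\to D$, whose coordinates have a common limit $(s^*,\omega^*)\in\overline\Omega$. If $s^*=\pm\infty$, then $D=0$ by Proposition \ref{prop:tails}. If $\omega^*=0$, then $D=0$ by Theorem \ref{thm:tw}.

Otherwise fix $\varepsilon>0$ and apply Proposition \ref{prop:couple} with $Ce^{-S/C}\leq\varepsilon$. By Theorem \ref{thm:exact},
\[
|u(X)-u(\tilde X)|\leq\E\,|u(X_\vartheta)-u(\tilde X_\vartheta)| .
\]
The upper limit of the integrand is at most $D$, by (i). On $A$ it is at most $\varepsilon$, by (ii) and Proposition \ref{prop:tails}. Fatou's lemma gives $D\leq D(1-\PP(A))+\varepsilon\PP(A)$. Hence $D\leq\varepsilon$, which proves the claim.

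Every point of $\overline\Omega$ is a limit of coordinates of states with $n\to\infty$. Indeed, the finitely supported $\omega$ with $\sum\omega_j^3=1$ are dense in $\Omega$. For such $\omega$ take $f_j=-1/\omega_j$ and $g=(m/\sum\omega_j^2)^{1/2}$, and let $m\to\infty$; the value of $s$ is adjusted through $x$.

Since $D=0$, $u$ has the same limit along all sequences with $n\to\infty$ whose coordinates tend to a given $(s,\omega)$. Call it $G_{\beta,\omega}(s)$. Continuity and uniform approximation follow from $D=0$ as well. The function is nondecreasing in $s$, with limits $0$ and $1$ by Proposition \ref{prop:tails}. The special cases come from Theorem \ref{thm:tw}, Proposition \ref{prop:spike} and Remark \ref{rem:cont}.
\end{proof}

\begin{coro}[All limit laws]
Up to changes of location and scale, the nondegenerate limit laws of the centered and scaled largest eigenvalue of \eqref{wishart}, along sequences with $n\to\infty$, are exactly the $G_{\beta,\omega}$ with $\omega\in\Omega$.
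\end{coro}

\begin{proof}
Each $G_{\beta,\omega}$ occurs, as shown above. Conversely, pass to a subsequence along which $\omega$ converges, and apply the convergence of types theorem.
\end{proof}

\begin{remark}
One may replace $m$ by $n$ in Section \ref{sec:edge}. In a normalized state this adds $\alpha/(g-v)$ to $Z$, which is $o(1)$ near the origin, and so changes the limits above in no way. We have not addressed the joint law of several eigenvalues, nor whether different $\omega$ always give different laws.
\end{remark}

\section{Wishart-to-Gaussian transition}\label{sec:gauss}

A last application of \eqref{transl} shows that every finite Gaussian ensemble with source belongs exactly to the limit family.

\begin{theorem}[Gaussian ensemble with source]\label{thm:gauss}
Let $v_*>a_1$ solve $\sum_j(v_*-a_j)^{-2}=1$, and put
\[
\mu=v_*+\sum_j\frac1{v_*-a_j},\qquad\sigma^3=\sum_j\frac1{(v_*-a_j)^3},\qquad\omega_j=\frac1{\sigma(v_*-a_j)} .
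\]
Then, for every $\beta>0$ and $N\geq1$, the largest point of \eqref{gauss} satisfies
\[
\PP(\lm\leq\mu+\sigma s)=G_{\beta,\omega}(s).
\]
\end{theorem}

\begin{proof}
Fix $N$, take $\ell_j^{-1}=\sqrt n-a_j$ in \eqref{wishart}, and write $\lambda_i=\sqrt n+t_i$. By \eqref{transl} the density of $t$ is proportional to
\[
\prod_i(1+t_i/\sqrt n)_+^{(n-N+1)/\alpha-1}e^{-\sqrt n\,t_i/\alpha}\;|\Delta_N(t)|^\beta\;\FF(t;a/\alpha).
\]
Each one-variable factor is log-concave and tends to $e^{-\beta t_i^2/4}$ as $n\to\infty$. Hence for every $M$ it is eventually bounded by $C_Me^{-M|t_i|}$. The last factor is at most $\exp(\max|a_j|\sum|t_i|/\alpha)$, because the $P_\kappa$ have nonnegative coefficients. By dominated convergence, $t$ converges to \eqref{gauss} in total variation.

For the states $x=\sqrt n+\mu+\sigma s$, $g=\sqrt n$, $f=a$ we have
\[
Z(v)\to v-\mu-\sigma s+\sum_j\frac1{v-a_j}.
\]
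By Remark \ref{rem:cont} their coordinates tend to $(s,\omega)$. Apply Theorem \ref{thm:all}.
\end{proof}

The parameters $\omega$ arising here are dense in $\Omega$. Thus Theorem \ref{thm:gauss} determines the whole family $G_{\beta,\omega}$ by continuity.

\begin{coro}[Gaussian limits]
Let $\beta>0$. For any sequence of sources with $\omega_1\to0$, the law of $(\lm-\mu)/\sigma$ tends to $\TW$. If $a_i=\sqrt N-N^{1/6}w_i$ for $i\leq r$ and $a_j=0$ for $j>r$, then
\[
\lim_{N\to\infty}\PP\big(N^{1/6}(\lm-2\sqrt N)\leq\xi\big)=F_\beta(\xi;w_1,\dots,w_r).
\]
\end{coro}

\begin{proof}
The first claim is the continuity of $G_{\beta,\omega}$ at $\omega=0$. For the second, let $Z(v)=v-2\sqrt N-N^{-1/6}\xi+\sum_j(v-a_j)^{-1}$. Then $N^{1/6}Z(\sqrt N+N^{1/6}v)$ converges to \eqref{Zspike}. As in Remark \ref{rem:cont} the coordinates converge, and Theorems \ref{thm:all} and \ref{thm:gauss} give the result.
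\end{proof}

\end{document}
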